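# Arbitrarily many coexisting cascade solutions of the Lorenz system

Claude

*Autonomous unpublished manuscript*

Chen and Zhao observed numerically that the Lorenz system has a cascade of solutions at small $b$, with alternating symmetry and similar bifurcation diagrams, and that neighbouring members can coexist. We prove that the cascade is infinite, in particular at $\sigma=10$, $r=28$. Its $n$-th member lies at $b\sim\mathrm{const}/n$, and the rescaled return maps converge to one explicit unimodal family. We then prove that the number of coexisting members is unbounded. For every $\sigma\ge10$ and small $b/\sigma$, there is an interval of $r$ on which stable periodic orbits of at least $c_0\sqrt{\sigma/b}$ consecutive orders coexist. For a set of $r$ of positive measure, at least $c_0\sqrt{\sigma/b}$ strange attractors with physical measures coexist. No computer assistance is used.

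The Lorenz system [1] is a standard example of dissipative chaos, and at the classical parameters it has a strange attractor by Tucker's theorem [2]. Much less is known about how many attractors it can have at once. Infinitely many strange attractors occur for suitably perturbed diffeomorphisms and families [3,4], and two can coexist in the Hénon family [5]. These theorems do not apply directly to a prescribed differential equation.

The equations are $\dot x=\sigma(y-x)$, $\dot y=x(r-z)-y$, $\dot z=xy-bz$. They commute with the reflection $(x,y,z)\mapsto(-x,-y,z)$. At $b=0$ the $z$-axis consists of fixed points, some of which are joined by heteroclinic orbits [6]. For small $b$, a trajectory can therefore descend slowly along the axis, leave it in a short pulse, and land on it higher up.

Such solutions were studied by Sparrow [7] and by Alfsen and Frøyland [8]. For large $r$ and $\sigma$, Fowler and McGuinness derived a return map with many cusps by matched asymptotics, and found multiple stable solutions [9]. Dullin, Schmidt, Richter and Grossmann found alternating bands of symmetric and asymmetric cycles, explained their spacing with Airy functions, and observed coexisting attractors [10]. Chen and Zhao [11] computed the first members of the cascade at $\sigma=10$, $r=28$, and inferred that it never ends. The arguments of [7–11] for these solutions are numerical or formal. The splitting into a pulse and an oscillatory descent used below comes from [9,10].

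In this Letter we prove the existence of the cascade and show that arbitrarily many of its members can coexist. A solution has *order* $n$ if $x$ vanishes $n$ times from the start of each pulse to the start of the next. A *strange attractor* means the support of an ergodic hyperbolic Sinai–Ruelle–Bowen (SRB) measure with a positive Lyapunov exponent and a basin of positive volume. The limiting family is

$$F_s(\theta,\eta)=\big(m\theta+s-c\log\cos(\theta+\eta),\;0\big),\qquad |\theta+\eta|<\pi/2. \tag{1}$$

**Theorem 1.** *For each $\sigma\ge10$ there is $r_*(\sigma)<1+2(\sigma+1)^2/\sigma$ such that the following holds for all $r>r_*(\sigma)$ outside a locally finite set, and in particular for $(\sigma,r)=(10,28)$. There are constants $0<m<1$, $c>0$, $\Theta_0>0$ and $\chi$ such that, when*

$$\frac{(\sigma+1)\Theta_0}{b}=n\pi+\chi+\frac{s}{1-m}, \tag{2}$$

*the rescaled Poincaré map of the solutions of order $n$, taken modulo the reflection, converges to $F_s$ as $n\to\infty$. The convergence is locally uniform, with all derivatives in $(\theta,\eta,s)$.*

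*For every large $n$, a stable periodic orbit of order $n$ exists on an interval of $b$ of length at least $\mathrm{const}\cdot n^{-2}$. It is symmetric for odd $n$, and one of a mirror pair for even $n$. A strange attractor of order $n$ exists on a set of $b$ of measure at least $\mathrm{const}\cdot n^{-2}$.*

**Theorem 2.** *There are $\varepsilon_0,c_0,C_0>0$ such that, for all $\sigma\ge10$ and $0<b\le\varepsilon_0\sigma$, the window $|r-r_*(\sigma)|\le C_0b$ contains*

*(a) an interval of length $c_0b$ on which stable periodic orbits of at least $c_0\sqrt{\sigma/b}$ consecutive orders coexist;*

*(b) a set of measure at least $c_0b$ on which at least $c_0\sqrt{\sigma/b}$ pairwise disjoint strange attractors coexist.*

Theorem 2 covers both $\sigma=10$ with $b\to0$ and $b=8/3$ with $\sigma\to\infty$. To our knowledge, it is the first unbounded lower bound on the number of strange attractors of the Lorenz system.

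We begin by scaling the equations. Multiply time by $\sigma+1$ and put

$$X=\frac{x}{\sqrt2(\sigma+1)},\quad Z=\frac{\sigma z}{(\sigma+1)^2},\quad R=\frac{\sigma(r-1)}{(\sigma+1)^2},\quad \varepsilon=\frac b{\sigma+1}.$$

With $\delta=1/(\sigma+1)$, $h=1-\delta$ and $k=2h$, the system becomes

$$X'=V,\qquad V'=-V+(R-Z)X,\qquad Z'=kX^2+2XV-\varepsilon Z. \tag{3}$$

We allow $\sigma=\infty$, that is, $\delta=0$. Write $w=Z-R$ and $\lambda(w)=-\frac12+\operatorname{Re}\sqrt{\frac14-w}$. For $\varepsilon=0$ and $p>0$, the fixed point $(0,0,R-p)$ has one positive eigenvalue, $\mu=\lambda(-p)$. The *pulse* is the branch of its unstable manifold that leaves with $X>0$.

**Lemma 1.** *For $10\le\sigma\le\infty$ and $0<p\le2$, the pulse tends to $(0,0,R+g(p))$. The function $g$ is analytic in $(p,k)$, is independent of $R$, and satisfies*

$$p-\frac{p^2}\sigma\le g\le p,\qquad \frac{\sigma-p}{\sigma+p}\le\frac{g\,g_p}{p}\le1. \tag{4}$$

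*Proof.* Let $W=V+hX$, $U=w-X^2$ and

$$K=2W^2+2h\delta X^2+w^2=2V^2+2kXV+kX^2+w^2.$$

Then $K'=-4\delta V^2$, $U'=kX^2$ and $X'=W-hX$. So $K\le p^2$, the pulse is bounded, and $\int X^2<\infty$. Since all derivatives are bounded, $X,V\to0$, and $w$ has a limit $g$ with $p+g=k\int X^2>0$. At the maximum of $X^2$ we have $V=0$, so $X^2\le p^2/k$. The identity $(V^2/2+UX^2/2+X^4/4)'=-V^2+hX^4$ gives

$$0\le p^2-g^2=4\delta h\int X^4\le \frac{p^2(p+g)}\sigma .$$

This proves the first pair of bounds. Since $g>0$, the limit point is normally attracting. Convergence at both ends is therefore exponential, locally uniformly for complex $(p,k)$. Hence $g$ is analytic, and we may differentiate in $p$.

Put $\xi=\partial_pX$, $\zeta=\partial_pw$ and

$$A=V\xi'-V'\xi,\qquad B=V\zeta-w'\xi,\qquad \Gamma=\partial_pK+4\delta V\xi-4\delta A .$$

Note that $w'=2XW$ and $\Gamma+4\delta A=4W(\xi+\xi')+2w\zeta$. The variational equations give

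$$A'=-A-XB,\qquad B'=-B+2hXA-\tfrac12X\Gamma,\qquad \Gamma'=4\delta XB,$$

and consequently

$$\big[\Gamma^2+8\delta(B^2+2hA^2)\big]'=-16\delta(B^2+2hA^2).$$

The functions $A$ and $B$ vanish at both ends, while $\Gamma$ goes from $\Gamma_-=2p$ to $\Gamma_+=2gg_p$. Thus $16\delta\int B^2\le\Gamma_-^2-\Gamma_+^2$, and in particular $|\Gamma_+|\le\Gamma_-$. By Cauchy–Schwarz and $\int X^2\le 2p/k$,

$$(\Gamma_--\Gamma_+)^2\le16\delta^2\int X^2\int B^2\le\frac p\sigma(\Gamma_-^2-\Gamma_+^2).$$

The second pair of bounds follows. ∎

Next we balance the pulse against the descent. Let $p\le 2$, $p<R$ and $g(p)\ge\frac14$. Put $P=R-p$, $Q=R+g(p)$, $N=R+\frac14$, $q=\mu+\frac12$ and $M(u)=\int_u^N\lambda(v-R)\,dv/v$. During the descent from $Q$ to $P$, the amplitude grows with exponent $D/\varepsilon$, where

$$D(p,R)=M(P)-M(Q)=\int_{-p}^{g}\frac{\lambda(w)\,dw}{R+w}=\sqrt N\log\frac{\sqrt N+q}{\sqrt N-q}-2q-\frac12\log\frac QP .$$

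Differentiation gives

$$D_p=\frac\mu P(1-m),\qquad m=\frac{g_pP}{2\mu Q}>0,\qquad \partial_R(RD)=\int_{-p}^g\frac{w\lambda(w)\,dw}{(R+w)^2}<0. \tag{5}$$

We call a zero of $D$ a *singular cycle*, and call it a *fold* if also $m=1$.

**Lemma 2.** *For each $\sigma\in[10,\infty]$ there is a fold $(p_*,R_*)$ with $R_*<2$. The folds with $R\le2$ form a compact set of triples $(k,p,R)$, and all have $g>\frac14$. For $R>R_*$ outside a locally finite set, there is a singular cycle with $g>\frac14$ and $m<1$. This includes $\sigma=10$, $r=28$.*

*Proof.* Define $p_1$ by $g(p_1)=\frac14$. By (4), $\frac14\le p_1\le0.26$ and $g(\frac12)\ge0.475$. Hence

$$D(p_1,\tfrac34)\ge2\log(1+\sqrt2)-\sqrt2-\tfrac12\log2>0.001,$$

$$D(\tfrac12,2)\le\tfrac32\log(2+\sqrt3)-\sqrt3-\tfrac12\log1.65<-0.006 .$$

By (5), $D(p_1,R)=0$ forces $R>\frac34$. At such a point $g_p>0.94$, $P/Q\ge0.49$ and $2\mu<0.43$, so $m>1$. Thus no fold has $p=p_1$. Also $D\to+\infty$ uniformly as $R-p\to0$, which gives compactness.

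Let $R_*$ be the least $R$ for which $D(p,R)\le0$ at some $p\ge p_1$. Then $R_*<2$, and $D(\cdot,R_*)$ is nonnegative with a zero $p_*$. This zero is not $p_1$, where $D_p$ would be negative. It is therefore an interior minimum, and so a fold.

For $R>R_*$ we have $D(p_*,R)<0$. If $R\le2$, then $D>0$ near $p=R$. If $R>2$, then (5) gives $RD(2,R)\ge\int_{-2}^2\lambda=\frac14$. In both cases $D$ has a zero $p>p_*$ with $m\le1$. The zero set is locally an analytic graph $R(p)$, whose critical points are the folds. By compactness, only finitely many critical values lie in any bounded range of $R$.

For $\sigma=10$, $r=28$ we have $R=270/121>2$, so there is a zero with $p>\frac12$. There (4) gives

$$m\le\frac{R-p}{(1-p/10)\,2\mu\,(R+g)}.$$

The right side decreases in $p$, and at $p=\frac12$ it is below $1.74/(0.95\cdot0.73\cdot2.7)<1$. ∎

We define $r_*(\sigma)=1+R_*(\sigma+1)^2/\sigma$.

To obtain a Poincaré map, we place a section at the end of the pulse. Fix a singular cycle with $g>\frac14$, and mark its values by the subscript $0$. Let $\Phi^t$ be the flow of (3). Let $L^t$ be the flow obtained by deleting $kX^2+2XV$, which we call the *linear flow*.

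We need both ends of the pulse to first order in $\varepsilon$. Consider functions $G_T$, for large $T$, defined for complex $|\varepsilon|\le\rho/T$ and for the other variables within a small complex distance $\rho$ of their base values. We shrink these domains when necessary. Call the family *regular* if it is holomorphic and uniformly bounded, and if $G_T-G_{\tilde T}=O(e^{-\gamma T})$ for $T\le\tilde T\le2T$ and some $\gamma>0$. If $|\varepsilon|T$ stays near a fixed $\tau<\rho/2$, a regular family satisfies

$$G_T=G^0+\varepsilon G^1+O(\varepsilon^2), \tag{6}$$

with $G^0$ and $G^1$ holomorphic and independent of $T$. To see this, telescope over $T,T/2,T/4,\dots$. By Cauchy's estimates, the first two $\varepsilon$-derivatives of the difference at level $S$ are $O(S^2e^{-\gamma S})$. Hence $\partial_\varepsilon^2G_T$ is bounded, and $G_T$ and $\partial_\varepsilon G_T$ converge exponentially at $\varepsilon=0$.

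Near the landing point $(0,0,Q_0)$, the transverse eigenvalues are $-\frac12\pm i\omega_0$, where $\omega=\sqrt{Q-N}$. For $0\le t\le T$, the level $Z$ stays within $O(\rho)$ of $Q_0$, so $(X,V)$ decays at rate $\frac12+O(\rho)$ under both flows. Put $\Psi_t=L^{-t}\Phi^t$. Then

$$\partial_t\Psi_t=\partial_ZL^{-t}(\Phi^t)\,(kX^2+2XV).$$

The first factor is $O((1+t)e^{C\rho t})$. The second is $O(e^{-(1-C\rho)t})$ times the squared initial amplitude. Thus $\Psi_T$ is regular and differs from the identity by $O(|X|^2+|V|^2)$.

Introduce coordinates $(a,\varphi,Q)$ by

$$\Psi_T=\big(a\cos\varphi,\ -a(\tfrac12\cos\varphi+\omega\sin\varphi),\ Q\big).$$

For $\varepsilon=0$ and $T=\infty$, the flow is $a'=-a/2$, $\varphi'=\omega$, $Q'=0$. Our section is $\Sigma=\{a=a_0\}$, with $a_0$ small and fixed. The base pulse crosses it once, transversally, at a point $(Q_0,\varphi_0)$. The reflection adds $\pi$ to $\varphi$.

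Near the departure point, we seek a solution on $[-T,0]$ with

$$Z(-T)=Pe^{\varepsilon T},\qquad (V/X)(-T)=v_1,\qquad X(0)=\rho,$$

where $P$ is near $P_0$ and $v_1$ is near $\mu_0$. With $v=V/X=\mu_0+u$, the equations are

$$X=\rho\, e^{-\int_t^0v},\qquad Z=Pe^{-\varepsilon t}+\int_{-T}^te^{-\varepsilon(t-\bar t)}(k+2v)X^2\,d\bar t,$$

$$u'+(1+2\mu_0)u=R-Z-p_0-u^2 .$$

Integrating the last equation from $-T$ gives a fixed-point problem on a ball $\sup|u|\le C\rho$. On this ball $|X|\le\rho e^{\mu_0t/2}$. The Lipschitz constant is $O(\rho)$, both in the supremum norm and in the norm $\sup e^{\gamma t}|u|$ with $\gamma=\mu_0/4$. So there is a unique solution, holomorphic in the data.

Compare two such solutions, with horizons $T\le\tilde T\le2T$ and any two values of $v_1$. On $[-T,0]$ their fixed-point equations differ by $O(e^{-(1+2\mu_0)(t+T)}+e^{-\mu_0T})$. The weighted norm then shows that the solutions differ by $O(e^{-\gamma(t+T)})$. Hence the endpoint is regular, and its expansion (6) does not involve $v_1$. For $\varepsilon=0$ it converges to a point of the pulse. Following it for a bounded time, we reach $\Sigma$ at

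$$\bar Q=R+g(R-P)+\varepsilon Q^1+O(\varepsilon^2),\qquad \bar\varphi=\varphi_0+o(1). \tag{7}$$

Here and below, $o(1)$ refers to $\varepsilon\to0$ with the other quantities tending to their base values.

The linear solution through the same initial point has slope $\tilde v=v+O(e^{\mu_0t})$. At time $0$ it reaches $Z=P$ and

$$X=\beta:=\rho\exp\int_{-T}^0(\tilde v-v).$$

For two horizons, the integrands differ by $O(\min\{e^{\mu_0t},e^{-\gamma(t+T)}\})$. So $\beta$ is also regular, and $\beta=\beta_0+o(1)$ with $\beta_0>0$.

Between the two ends, the linear flow is solved by Bessel functions. The function $e^{t/2}X$ is a combination of $J_\nu$ and $Y_\nu$ at $2\sqrt Z/\varepsilon$, with $\nu=2\sqrt N/\varepsilon$. Put

$$\Theta(Z)=\int_N^Z\sqrt{u-N}\,\frac{du}u,\qquad H(Z)=\int_Z^N\sqrt{N-u}\,\frac{du}u,\qquad q(Z)=\sqrt{N-Z}.$$

Debye's formulas [12] state that, with relative errors $O(\varepsilon)$,

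$$J_\nu\pm iY_\nu\sim\sqrt{\frac{\varepsilon}{\pi\sqrt{Z-N}}}\;e^{\pm i(\Theta/\varepsilon-\pi/4)}\qquad(Z>N),$$

$$J_\nu\sim\sqrt{\frac\varepsilon{4\pi q}}\,e^{-H/\varepsilon},\qquad Y_\nu\sim-\sqrt{\frac\varepsilon{\pi q}}\,e^{H/\varepsilon}\qquad(0<Z<N).$$

They are locally uniform in $Z$ and may be differentiated. They come from simple saddle points, and remain uniform when the order and the argument move a bounded complex distance.

Set $\psi=\Theta(Q)/\varepsilon+\varphi+\pi/4$. The linear solution with initial data $(a_0,\varphi,Q)$ is

$$e^{t/2}X=a_0\sqrt{\pi\omega/\varepsilon}\,\big[(\sin\psi+O(\varepsilon))J_\nu-(\cos\psi+O(\varepsilon))Y_\nu\big].$$

At a level $Z<N$ it therefore equals

$$(X,V)=a_0\sqrt{\omega/q}\;e^{(M(Z)-M(Q))/\varepsilon}\big[(1,\,q-\tfrac12)\cos\psi+O(\varepsilon)\big]. \tag{8}$$

We can now identify the return map. For an integer $n$, define $p_n=p_n(k,R,\varepsilon)$ near $p_0$ by

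$$\Theta\big(R+g(p_n)\big)=\varepsilon(n\pi-\varphi_0-\pi/4). \tag{9}$$

This is possible because $g_p>0$. On $\Sigma$ use the coordinates

$$\theta=\Theta(Q)/\varepsilon+\varphi_0+\pi/4-n\pi,\qquad \eta=\varphi-\varphi_0,$$

so that $\psi=n\pi+\theta+\eta$. For fixed parameters, the *cells* $|\theta|<\pi/2$ belonging to different $n$ are disjoint.

**Proposition.** *Let $\varepsilon\to0$ and $(k,R,p_n)\to(k_0,R_0,p_0)$, with $D(p_n,R)=O(\varepsilon)$. The first return to $\Sigma$, composed with the reflection if $n$ is odd, is $F_s+o(1)$. Here $m$ is the base value in (5), and for a constant $s_0$,*

$$c=2m\omega_0,\qquad s=s_0-c\,D(p_n,R)/\varepsilon . \tag{10}$$

*The error tends to zero on compact subsets of $|\theta+\eta|<\pi/2$, with all derivatives in $\theta$, $\eta$, $R/\varepsilon$ and $1/\varepsilon$. For a suitable choice of $\varphi_0$ modulo $2\pi$, these passages have order $n$.*

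*Proof.* Take $T=\tau/\varepsilon$ with $\tau$ small and fixed. Keeping $T$ unchanged, we allow bounded complex changes of $R/\varepsilon$ and $1/\varepsilon$, and small complex changes of $\theta$ and $\eta$. All estimates below are uniform under these changes, so the derivative bounds follow from Cauchy's estimates.

Let $P_n=R-p_n$ and $Q_n=R+g(p_n)$. Using the real reference parameters, put

$$t_*=\varepsilon^{-1}\log(Q_n/P_n),\qquad E(t)=\int_0^t\lambda(Q_ne^{-\varepsilon\bar t}-R)\,d\bar t.$$

The function $E$ first decreases and then increases, and $E(t_*)=D/\varepsilon=o(1/\varepsilon)$. Hence $E\le-2\gamma_1/\varepsilon$ on $[T,t_*-T]$ for some $\gamma_1>0$.

Fix $\vartheta>0$ with $\vartheta t_*\le\gamma_1/\varepsilon$. As long as $Z=Q_ne^{-\varepsilon t}+o(1)$, the propagator of the $(X,V)$ equations from $\bar t$ to $t$ is bounded by

$$C\exp\big(E(t)-E(\bar t)+\vartheta(t-\bar t)\big). \tag{11}$$

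Indeed, cut time into intervals of a large fixed length $\ell$. On each one, the propagator is within $o(1)$ of a matrix exponential of norm at most $C(1+\ell)e^{\ell\lambda}$. Multiplying these bounds gives (11).

Start from $(Q,\varphi)\in\Sigma$. By the definition of $\Psi_T$, the true solution agrees at time $T$ with the linear solution (8). Follow (3) until $t_1=t_*-T+\hat t$, where $\hat t$ is bounded, and then follow the linear flow for a further time $T$.

By (11) and a continuation argument, $(X,V)=O(e^{-\gamma_1/\varepsilon})$ on $[T,t_1]$, and

$$Z-Qe^{-\varepsilon t}=O(\varepsilon^{-1}e^{-2\gamma_1/\varepsilon}).$$

Variation of constants and (11) now bound the deviation from the linear solution by $O(\varepsilon^{-2}e^{-\gamma_1/\varepsilon})e^{E(t)}$. So (8) holds at $t_1$ and at $t_1+T$, with error $o(1)$. In particular, $v_1=(V/X)(t_1)=\mu_0+O(\tau)+o(1)$ is an admissible slope for the departure problem.

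Let $P=Z(t_1+T)$. The point at time $t_1$ is the initial point of the departure solution with data $(P,v_1)$, reflected if $n$ is odd, precisely when $X(t_1+T)=(-1)^n\beta$. By (8), this condition reads

$$M(P)-M(Q)=\varepsilon\big[C_1-\log\cos(\theta+\eta)+o(1)\big], \tag{12}$$

where $C_1=\log(\beta_0\sqrt{q_0/\omega_0}/a_0)$. Since $P-P_n$ and $Q-Q_n$ are $O(\varepsilon)$, we also have

$$M(P)-M(Q)=D(p_n,R)-\frac{\mu_0}{P_0}(P-P_n)-\frac{Q-Q_n}{2Q_0}+o(\varepsilon).$$

After division by $\varepsilon$, equation (12) is affine in $\hat t$ up to $o(1)$, with slope $\mu_0$. By Rouché's theorem it has a unique bounded solution. This solution is holomorphic, and real for real data.

The true orbit thus follows the departure solution and the pulse to its next crossing of $\Sigma$, given by (7). Eliminating $P$ gives

$$\bar Q-Q_n=m(Q-Q_n)-2mQ_0\big[D+\varepsilon\log\cos(\theta+\eta)-\varepsilon C_1\big]+\varepsilon Q^1+o(\varepsilon).$$

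Since $\theta=\omega_0(Q-Q_n)/(\varepsilon Q_0)+o(1)$, this is (1) with the constants (10).

It remains to count the zeros of $X$. The estimates up to $t_1$ hold for every real $\varphi$ with $\cos\psi$ bounded away from zero. Lift the argument of $(X,V)$ continuously, starting from the lift determined by $\varphi$. If the parameters, $Q$ and $\varphi$ move with $\psi$ fixed, the final slope stays near $\mu_0$, so the final lift cannot gain a half-turn. Adding $\pi$ to $\varphi$ adds one half-turn.

Because $X'=V$, every zero of $X$ is crossed in the same sense. The number of zeros per passage is therefore $n$ plus a constant. The sign $(-1)^n$ shows that the constant is even, and we absorb it in $\varphi_0$. ∎

We turn to the attractors of the limiting family. We use the following case of Berger's theorem [13, Main Theorem]. There is $\alpha_0>-2$ such that, for every sufficiently $C^2$-small $\mathcal B$, the map

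$$(x_1,x_2)\mapsto(x_1^2+\alpha,0)+\mathcal B(x_1,x_2,\alpha)$$

has an ergodic hyperbolic physical SRB measure for a subset of $[-2,\alpha_0]$ of relative measure greater than $\frac12$. It matters for Theorem 2 that this bound is independent of $\mathcal B$.

**Lemma 3.** *Let $0<m\le1$ and $c>0$. There are intervals $I_0,I_1$ and a constant $\kappa>0$ with the following property. Every analytic family of embeddings that is sufficiently $C^2$-close to $F_s$ on a suitable compact set has*

*(i) an attracting fixed point for all $s\in I_0$;*

*(ii) an ergodic hyperbolic SRB measure for all $s$ in a subset of $I_1$ of measure at least $\kappa$.*

*Both lie in $|\theta|<\pi/2$.*

*Proof.* The map $f_s(\theta)=m\theta+s-c\log\cos\theta$ is strictly convex and tends to $+\infty$ at $\pm\pi/2$. Its critical point is $\theta_c=-\arctan(m/c)$, and its critical value is $\theta_v=s+\mathrm{const}$. Take for $I_0$ a small interval around the value of $s$ at which $\theta_v=\theta_c$. This gives (i).

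For that value and all smaller $s$, there is a fixed point $\theta_r>\theta_c$ with multiplier $\Lambda>1$. As $\theta_v$ decreases from $\theta_c$ to $-\pi/2$, the difference $\Delta(s)=f_s(\theta_v)-\theta_r$ goes from a negative value to $+\infty$. So it vanishes at some $s_1$. There, strict convexity gives

$$\frac1{|f'(\theta_v)|}+\frac1\Lambda<\frac{\theta_c-\theta_v}{\theta_r-\theta_v}+\frac{\theta_r-\theta_c}{\theta_r-\theta_v}=1 .$$

Hence $\Delta'(s_1)=\Lambda/(\Lambda-1)-|f'(\theta_v)|<0$.

We now apply the usual homoclinic rescaling [14]. Extend the linearizing coordinate at $\theta_r$ along the increasing branch to a neighbourhood of $[\theta_c,\theta_r]$. Let $u_c(s)$ be the coordinate of $\theta_c$, and let $u$ be the displacement from it. Then $f_s^{\,j+2}$ has the form

$$u\mapsto\Lambda^j\big(d(s)+e(s)u^2+O(u^3)\big)-u_c(s),$$

with $d(s_1)=0$, $d'(s_1)\ne0$ and $e(s_1)\ne0$. Put $x_1=\Lambda^jeu$ and $\alpha=\Lambda^je(\Lambda^jd-u_c)$. The map becomes $x_1\mapsto x_1^2+\alpha+O(\Lambda^{-j})$ on bounded complex sets.

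As a function of $\Lambda(s_1)^j(s-s_1)$, the factor $\Lambda^jd-u_c$ converges to a nonconstant affine function. So for large $j$, $\alpha$ is an analytic parameter that covers $[-4,4]$ on some interval $I_1$ of $s$.

Fix a large $j$, and then let $x_2$ be a sufficiently large multiple of $\eta$. On $[-4,4]^3$, the map $F_s^{\,j+2}$ is then as $C^2$-close to $(x_1^2+\alpha,0)$ as we wish. The same holds for every family close enough to $F_s$.

Cut off the error outside $[-3,3]^3$ and apply Berger's theorem. Orbits that reach $|x_1|\ge3$ escape, and $x_2$ is small after one step. The measure is therefore carried by the region where the map was not modified. Averaging it over $j+2$ iterates gives (ii). The change of parameter $\alpha\mapsto s$ is fixed, so $\kappa$ does not depend on the perturbation. ∎

These objects pass to the Lorenz flow. A fixed point gives a stable periodic orbit, which is one of a mirror pair for even $n$. For odd $n$, it is symmetric and closes after two pulses. For an SRB measure, we lift it through the reflection, take an ergodic component, and suspend it with the bounded smooth return time. The result is an ergodic hyperbolic SRB measure of the flow, whose basin has positive volume by [15]. Each of these attractors meets $\Sigma$ only in its own cell and the mirror image of that cell. Attractors of different orders are therefore disjoint.

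*Proof of Theorem 1.* Take the singular cycle with $m<1$ from Lemma 2, and put $\Theta_0=\Theta(Q_0)$. If $\Theta_0/\varepsilon-n\pi$ is bounded, then $p_n-p_0=O(\varepsilon)$. Linearizing (9) and (10), and using (5), we find

$$s=s_0+(1-m)\big(\Theta_0/\varepsilon+\varphi_0+\pi/4-n\pi\big)+o(1).$$

Up to $o(1)$, this is (2) with $\chi=-\varphi_0-\pi/4-s_0/(1-m)$. The Proposition gives the convergence. Lemma 3 gives the attractors, and $|db/ds|$ is of order $n^{-2}$. ∎

At a fold, $s$ depends on $n$ only through a quadratic term. Many cells then carry almost the same map at the same time, and this produces the coexistence.

*Proof of Theorem 2.* By the compactness in Lemma 2, it suffices to obtain uniform constants for all folds $(k,p_*,R_*)$ in a small neighbourhood of one base fold. At the base fold $m=1$, and $b_1:=-cD_R>0$ by (5).

Fix a small $\varrho>0$. Let $\mathcal N$ be the set of $n$ for which $|p_n-p_*|\le\varrho\sqrt\varepsilon$ at $R=R_*$. By (9), consecutive values of $p_n$ are a distance of order $\varepsilon$ apart. So $\mathcal N$ consists of at least $\mathrm{const}\cdot\varrho\,\varepsilon^{-1/2}$ consecutive integers.

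Put $R=R_*+\varepsilon\zeta$ with $\zeta$ bounded. This moves $p_n$ by $O(\varepsilon)$. Since $D=D_p=0$ at the fold, Taylor's formula and (10) show that the parameter of the $n$-th cell satisfies

$$s_n(\zeta)=s_0+b_1\zeta+O(\varrho^2)+o(1),\qquad \frac{ds_n}{d\zeta}=b_1+o(1), \tag{13}$$

uniformly for $n\in\mathcal N$. The Proposition applies uniformly to all these cells, with the same section $\Sigma$.

Choose $\varrho$ small, and then the neighbourhood and $\varepsilon$ small. By (13), there is a fixed interval of $\zeta$ on which $s_n\in I_0$ for every $n\in\mathcal N$. Lemma 3(i) then gives coexisting stable periodic orbits of all these orders.

By (13) again, there is a fixed bounded interval $\mathcal I$ with $s_n(\mathcal I)\supset I_1$ for every $n\in\mathcal N$. By Lemma 3(ii), the $n$-th cell has a strange attractor on a set $\mathcal E_n\subset\mathcal I$ of measure at least $\kappa_1=\kappa/(2b_1)$. The counting function $\mathcal C=\sum_n\mathbf 1_{\mathcal E_n}$ satisfies

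$$0\le\mathcal C\le|\mathcal N|,\qquad\int_{\mathcal I}\mathcal C\,d\zeta\ge\kappa_1|\mathcal N| .$$

Hence $\mathcal C\ge\kappa_1|\mathcal N|/(2|\mathcal I|)$ on a set of measure at least $\kappa_1/2$.

Finally, $r-r_*=b(1+1/\sigma)\zeta$ and $\varepsilon^{-1/2}\ge\sqrt{\sigma/b}$. This gives (a) and (b). ∎

In conclusion, the cascade of [11] is infinite. Its members are asymptotically equally spaced in $1/b$, and their symmetry alternates because each additional half-turn around the $z$-axis reverses the next pulse. Modulo the reflection, the odd and even series have the same limit (1). Near $r_*(\sigma)$, at least a constant times $\sqrt{\sigma/b}$ members coexist, either as stable periodic orbits or as strange attractors. Thus no bound on the number of strange attractors holds throughout the Lorenz family, even with $\sigma=10$ or $b=8/3$ held fixed. The results are asymptotic: we have not computed $\varepsilon_0$, and we do not describe the crises or the fractal basins seen in [11].

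[1] E. N. Lorenz, J. Atmos. Sci. **20**, 130 (1963).

[2] W. Tucker, Found. Comput. Math. **2**, 53 (2002).

[3] E. Colli, Ann. Inst. H. Poincaré Anal. Non Linéaire **15**, 539 (1998).

[4] P. G. Barrientos and J. D. Rojas, *Typical coexistence of infinitely many strange attractors*, arXiv:2102.08316.

[5] M. Benedicks and L. Palmisano, *Coexistence phenomena in the Hénon family*, arXiv:1811.00517.

[6] H. Kokubu and R. Roussarie, J. Dynam. Differential Equations **16**, 513 (2004).

[7] C. Sparrow, *The Lorenz Equations: Bifurcations, Chaos, and Strange Attractors* (Springer, 1982).

[8] K. H. Alfsen and J. Frøyland, Phys. Scr. **31**, 15 (1985).

[9] A. C. Fowler and M. J. McGuinness, Physica D **5**, 149 (1982); Phys. Lett. A **92**, 103 (1982).

[10] H. R. Dullin, S. Schmidt, P. H. Richter and S. K. Grossmann, *Extended phase diagram of the Lorenz model*, arXiv:nlin/0504024.

[11] Z. Chen and H. Zhao, *Cascade solutions of the Lorenz system*, arXiv:2111.14097.

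[12] G. N. Watson, *A Treatise on the Theory of Bessel Functions*, 2nd ed. (Cambridge, 1944), Chap. VIII.

[13] P. Berger, *Abundance of non-uniformly hyperbolic Hénon-like endomorphisms*, Astérisque **410** (2019); arXiv:0903.1473.

[14] J. Palis and F. Takens, *Hyperbolicity and Sensitive Chaotic Dynamics at Homoclinic Bifurcations* (Cambridge, 1993).

[15] C. Pugh and M. Shub, Trans. Amer. Math. Soc. **312**, 1 (1989).
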